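\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\define}{\textbf}
\newcommand{\isom}{\cong}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Hyperplane fields and ample quotients]{Hyperplane fields and ample quotients of the tangent bundle}
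\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a projective manifold whose tangent bundle has an ample quotient bundle is a projective space or a Fano contact manifold, and that on a weak Fano manifold, every corank one subbundle of the tangent bundle is pulled back from a contact structure on a possibly singular Fano variety.  An appendix shows that every such contact structure becomes a subbundle on a suitable resolution.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a smooth complex projective variety of dimension $n$, and let
\[
\psi: T_X \to Q
\]
be a map to a vector bundle of rank $q$, with $1\leq q\leq n$.  Counting conditions, one expects $\psi$ to drop rank along a locus of dimension $q-1$, and by a theorem of Fulton and Lazarsfeld \cite{fl} this locus is nonempty when $\Omega_X\otimes Q$ is ample.  Surjective maps, or equivalently subbundles of $T_X$, are therefore rare.  The problem we consider is to describe them when $Q$ or $-K_X$ is positive.

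If it is the subbundle that is assumed ample, the answer is well known.  Mori proved that $T_X$ is ample only for $X=\P^n$ \cite{mori}, and after work of Wahl \cite{wahl} and Campana--Peternell \cite{cp}, Andreatta and Wi\'sniewski reached the same conclusion whenever $T_X$ contains a nonzero ample locally free subsheaf \cite{aw}.  For quotients, the general results we know of concern two extreme cases.  When $\ker\psi$ is integrable and $X$ is \emph{weak Fano} (that is, $-K_X$ is nef and big), Druel showed that $\ker\psi$ is the relative tangent bundle of a smooth morphism \cite{druel}; for $q=1$, Druel, Pereira, Pym, and Touzet have recently extended this to foliations with small singular set \cite{dppt}.  When $q=1$ and $\ker\psi$ is a contact structure, $X$ is either Fano with $b_2=1$ or a projectivized tangent bundle, by theorems of Kebekus--Peternell--Sommese--Wi\'sniewski \cite{kpsw} and Demailly \cite{demailly}.  Between these extremes there are results for particular varieties: see \cite{ghs} for subbundles of $T_{\P^n}$, and \cite{acm} for possibly singular distributions on several families of Fano manifolds.

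Here we make no assumption about the Lie bracket on $\ker\psi$.  We solve the problem for ample $Q$ of any rank, and for line bundle quotients on any weak Fano manifold, by showing that everything reduces to contact structures.  The terminology is as follows.

\begin{definition}\label{def:field}
A \define{hyperplane field} on a smooth variety $X$ is a line bundle $L$ together with a nowhere vanishing section $\theta$ of $\Omega_X\otimes L$, i.e., a surjection $\theta:T_X\to L$.  It is a \define{contact structure} if $\dim X=2k+1$ and $\theta\wedge(d\theta)^k$ vanishes nowhere.

A \define{Fano contact variety} is a normal projective variety $W$ with canonical singularities, together with an ample line bundle $L_W$ and an $L_W$-valued contact structure $\theta_W$ on the smooth locus $W_\reg$.
\end{definition}

The name is justified by the formula $-K_W=(k+1)L_W$.  We allow $k=0$, so that $\P^1$ is a Fano contact variety, with $L_W=T_{\P^1}$.  The standard smooth examples are the closed orbits in the projectivized adjoint representations of simple groups, among them $\P^{2k+1}$ with $L_W=\O(2)$; see \cite{beauville}.  Larger nilpotent orbits give singular examples, and singular contact varieties in general have been studied by \'Smiech \cite{smiech}.

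Our main results are the following two theorems.

\begin{theorem}\label{thm:ample}
Let $X$ be a smooth projective variety of dimension $n$, and let $\psi:T_X\to Q$ be a surjection onto a nonzero ample vector bundle.  Then either
\begin{enumerate}
\item $X\isom\P^n$ and $\psi$ is an isomorphism, or
\item $Q$ is a line bundle, $\psi$ is a contact structure, and $X$ is Fano.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:fano}
Let $\theta:T_X\to L$ be a hyperplane field on a smooth projective variety $X$, and assume that $-K_X$ or $L$ is nef and big.  Then there is a surjective morphism $f:X\to W$ with connected fibers, onto a Fano contact variety $(W,L_W,\theta_W)$, such that
\[
L=f^*L_W \quad\text{and}\quad \theta=f^*\theta_W \ \text{ on } f^{-1}(W_\reg).
\]
\end{theorem}

In particular, on a Fano manifold with $b_2=1$, every corank one subbundle of the tangent bundle is a contact structure.  The integrable case of Theorem \ref{thm:fano} is the case $W=\P^1$, where one recovers Druel's theorem in codimension one.  Another consequence is a list of the hyperplane fields on all flag varieties (Corollary \ref{cor:flag}).

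Both proofs use the degeneracy loci of a skew-symmetric map of vector bundles associated to $\theta$.  We show in \S\ref{sec:loci} that along any subvariety, the rank of this map controls which powers of $c_1(L)$ are nonzero.  The mechanism is that of Bott's vanishing theorem \cite{bott}, which Martinet extended to nonintegrable Pfaffian systems \cite{martinet}; the point here is to apply it on the degeneracy loci themselves, and on isotropic subvarieties.  This reduces Theorem \ref{thm:ample} to Mori's theorem.

For Theorem \ref{thm:fano}, we follow the plan used for foliations in \cite{dppt}: prove that $L$ is nef, and then invoke the base point free theorem.  For a foliation, $L$ has degree zero on every curve tangent to $\ker\theta$, and nefness follows quickly.  This is false for a general hyperplane field, and the substitute in \S\ref{sec:curves} is a comparison between our Chern class relation and the deformation theory of rational curves.

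Two related problems are not treated here.  One is the classification of Fano contact varieties, whose smooth case is the subject of the LeBrun--Salamon conjecture \cite{ls}; our arguments do not depend on it.  The other is to describe subbundles of higher corank on Fano manifolds when the quotient is not ample.  Corollary \ref{cor:big} gives some information in this direction.

\section{Preliminaries}\label{sec:prelim}

We work over $\C$, and varieties are irreducible.  For a vector bundle $E$, we let $E(x)$ denote the fiber at $x$, and $\P(E)$ the bundle of rank one quotients.  Tensor products of line bundles are sometimes written additively.

\subsection{Atiyah bundles}\label{subsec:atiyah}

Let $L$ be a line bundle on a smooth variety $X$, and let $\hat X$ be the complement of the zero section in $L^*$.  Sections of $L$ are the functions of weight one on $\hat X$.  The \emph{Atiyah bundle} $A_L$ is the vector bundle on $X$ whose sections are the $\C^*$-invariant vector fields on $\hat X$.  The Euler field $\epsilon$ gives an exact sequence
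\begin{equation}\label{eqn:atiyah}
0\to \O_X \xrightarrow{\ \epsilon\ } A_L \to T_X \to 0,
\end{equation}
whose class in $H^1(X,\Omega_X)$ is $c_1(L)$, up to a nonzero constant \cite{atiyah}.  For instance, on $\P^1$ we have $A_{\O(d)}\isom\O(1)^{\oplus 2}$ for $d\neq 0$.  A morphism $g:Y\to X$ of smooth varieties induces a map $dg:A_{g^*L}\to g^*A_L$ preserving $\epsilon$.

If $y$ is a smooth point of a subvariety $Y\subseteq X$, we write $A_y(Y)\subseteq A_L(y)$ for the inverse image of $T_yY$.  It has dimension $\dim Y+1$.

\subsection{Twisted forms}\label{subsec:forms}

A section $\theta$ of $\Omega_X\otimes L$ determines a one-form $\hat\theta$ of weight one on $\hat X$.  In a local trivialization, $\theta$ is a one-form $\alpha$, and $\hat\theta=t\alpha$ for a fiber coordinate $t$.  The forms $\alpha\wedge(d\alpha)^k$ glue to a section $\theta\wedge(d\theta)^k$ of $\Omega_X^{2k+1}\otimes L^{\otimes(k+1)}$, and we set
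\[
D_k(\theta)=\{x\in X \mid \theta\wedge(d\theta)^{k+1} \text{ vanishes at } x\}.
\]
The two-form $d\hat\theta=dt\wedge\alpha+t\,d\alpha$ defines a skew-symmetric map
\begin{equation}\label{eqn:omega}
\omega: A_L\to A_L^*\otimes L, \qquad\text{with}\quad \omega(\epsilon)=\theta.
\end{equation}
Here $\Omega_X$ is regarded as a subbundle of $A_L^*$.  At a point where $\alpha\neq0$, the rank of $\omega$ is two more than the rank of $d\alpha$ on $\ker\alpha$.  So away from the zeroes of $\theta$, the set $D_k(\theta)$ is the locus where $\rk\omega\leq 2k+2$.  The construction of $\omega$ commutes with pullback, and hence pulling back cannot increase its rank.

A subvariety $E\subseteq X$ is \emph{isotropic} if $\theta$ restricts to zero as a form on $E_\reg$.  Then $d\hat\theta$ restricts to zero over $E_\reg$, so $\omega$ maps $A_y(E)$ into its own annihilator, for all $y\in E_\reg$.

We also need a standard fact about ordinary forms.

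\begin{lemma}\label{lemma:regular}
Let $h:Y\to V$ be a surjective projective morphism of smooth varieties, and let $\beta$ be a rational $p$-form on $V$.  If $h^*\beta$ is regular, so is $\beta$.
\end{lemma}

\begin{proof}
Working locally on $V$ and cutting $Y$ by general hyperplanes, we may assume $h$ is generically finite.  It is then finite over the complement of a set of codimension two, and there $(\deg h)\,\beta$ is the trace of a regular form.
\end{proof}

\subsection{Rational curves}\label{subsec:curves}

Let $X$ be smooth and projective of dimension $n$.  We use two results about the scheme $\Hom(\P^1,X)$.

\smallskip
(R1) \emph{Bend and break} \cite[Proposition 3.2]{debarre}.  Suppose $u:\P^1\to X$ moves in a family of dimension at least two of maps with $u(0)=x$ and $u(\infty)=y$, where $x\neq y$.  Then $u_*[\P^1]$ is numerically equivalent to a sum of at least two rational curves.

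\smallskip
(R2) \emph{Cosections}.  Let $M\subseteq\Hom(\P^1,X)$ be an open subscheme, with evaluation map $\ev:M\times\P^1\to X$ and projection $p:M\times\P^1\to M$.  If there is a surjection $R^1p_*\ev^*T_X\to\O_M$, then every irreducible component of $M$ through a point $u$ has dimension at least $-K_X\cdot u_*[\P^1]+n+1$.

\smallskip
This is a consequence of Kiem and Li's reduction of the normal cone.  By \cite[\S6]{bf}, $M$ has a perfect obstruction theory, dual to $Rp_*\ev^*T_X$.  Locally the latter is a complex of vector bundles $E_0\to E_1$, and the obstruction theory gives a cone of pure dimension $\rk E_0$ in $E_1$, containing the zero section.  By \cite[\S4]{kl}, the cone is supported in the kernel of the composite surjection $E_1\to\O_M$.  Each component of $M$ therefore has dimension at least $\rk E_0-\rk E_1+1$.

\subsection{Linear systems}\label{subsec:systems}

Again $X$ is smooth and projective of dimension $n$.  Let $L$ be a nef line bundle and $\Delta$ an effective divisor on $X$.

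\smallskip
(L1) Suppose $aL+\Delta-K_X$ is nef and big for some integer $a>0$, and $h^0(jL+\Delta)=h^0(jL)$ for all $j\gg0$.  Then $mL$ is globally generated for all $m\gg 0$.  For $\Delta=0$ this is the base point free theorem \cite[Theorem 3.3]{km}; in general it is \cite[Theorem 2.1]{fujino}, applied to the sub-klt pair $(X,-\Delta)$.

\smallskip
(L2) If $L$ is big and $L^{n-1}\cdot\Delta=0$, then $h^0(jL+\Delta)=h^0(jL)$ for all $j>0$ \cite[Theorem B]{fkl}.

\smallskip
(L3) If $X$ is weak Fano, its closed cone of curves is generated by finitely many rational curves, and each extremal ray can be contracted.  This is the cone theorem \cite[Theorem 3.7]{km}, applied to a klt pair $(X,B)$ with $-(K_X+B)$ ample.

\section{Degeneracy loci}\label{sec:loci}

We begin with a form of Bott's vanishing theorem that requires neither integrability nor constant rank.

\begin{lemma}\label{lemma:bott}
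Let $N$ be a line bundle on a smooth projective variety $Y$, and let $\phi:A_N\to V$ be a map of vector bundles such that $\phi(\epsilon)$ vanishes nowhere.  If $\phi$ has rank at most $r$ at every point, then $c_1(N)^r=0$ in $H^{2r}(Y,\C)$.
\end{lemma}

\begin{proof}
Using a Hermitian metric, choose a $C^\infty$ section $\lambda$ of $V^*$ with $\lambda(\phi(\epsilon))=1$.  Then $a=\lambda\circ\phi$ is a $C^\infty$ section of $A_N^*$ with $a(\epsilon)=1$.  So $\bar\partial a$ is a $(0,1)$-form with values in $\Omega_Y\subset A_N^*$, and up to sign it represents the class of the extension \eqref{eqn:atiyah} for $N$.

Since $\phi$ is holomorphic, $\bar\partial a=(\bar\partial\lambda)\circ\phi$.  At a point $y$, this form takes its values in the subspace of $\Omega_Y(y)$ consisting of the functionals on $A_N(y)$ which kill both $\epsilon$ and $\ker\phi(y)$.  As $\epsilon\notin\ker\phi(y)$, that subspace has dimension $\rk\phi(y)-1<r$.  Hence the $(r,r)$-form $(\bar\partial a)^r$ is identically zero.  Thus $c_1(N)^r$ vanishes in $H^r(Y,\Omega_Y^r)$, and by Hodge theory it vanishes in $H^{2r}(Y,\C)$.
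\end{proof}

\begin{proposition}\label{prop:rank}
Let $\theta$ be a section of $\Omega_X\otimes L$ on a smooth variety $X$.  Let $Y\subseteq X$ be a projective subvariety of dimension $m$, containing no zero of $\theta$, and such that $L^m\cdot Y\neq 0$.  Then $\omega$ is injective on $A_y(Y)$ for general $y\in Y$.  Consequently:
\begin{enumerate}
\item If $Y\subseteq D_k(\theta)$, then $m\leq 2k+1$.
\item If $Y$ is contained in an isotropic subvariety $E$ and meets $E_\reg$, then $m<\codim E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g:\tilde Y\to X$ be a projective resolution of $Y$, and let $\phi$ be the composition
\[
A_{g^*L}\xrightarrow{\ dg\ } g^*A_L \xrightarrow{\ g^*\omega\ } g^*(A_L^*\otimes L).
\]
By \eqref{eqn:omega}, the section $\phi(\epsilon)$ vanishes nowhere.  If $\phi$ were not generically injective, it would have rank at most $m$ everywhere, and Lemma \ref{lemma:bott} would give $L^m\cdot Y=0$.  This proves the first assertion.

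It follows that $\rk\omega\geq m+1$ at a general point of $Y$, which gives (1).  For (2), a general point $y\in Y$ lies in $E_\reg$, and $A_y(Y)\subseteq A_y(E)$.  So $\omega$ embeds $A_y(Y)$ in the annihilator of $A_y(E)$, a space of dimension $\codim E$.
\end{proof}

\begin{corollary}\label{cor:divisor}
Let $\theta:T_X\to L$ be a hyperplane field on a smooth projective variety of dimension $n$, with $L^n\neq0$.  Then $n=2k+1$ is odd, and $\theta\wedge(d\theta)^k$ is a nonzero section of $K_X+(k+1)L$.  Every component $\Gamma$ of its zero divisor $\Delta$ satisfies $L^{n-1}\cdot\Gamma=0$.
\end{corollary}

\begin{proof}
Taking $Y=X$ shows that the skew-symmetric map $\omega$ generically has rank $n+1$.  Hence $n=2k+1$, and $\theta\wedge(d\theta)^k\neq0$.  If $k=0$ then $\Delta=0$.  Otherwise, $\Gamma$ is a subvariety of $D_{k-1}(\theta)$ of dimension $2k$, so $L^{n-1}\cdot\Gamma=0$ by Proposition \ref{prop:rank}(1).
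\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ample}]
First suppose $Q=L$ is a line bundle.  Since $L$ is ample, the divisor $\Delta$ of Corollary \ref{cor:divisor} is zero.  So $\psi$ is a contact structure, and $-K_X=(k+1)L$ is ample.

Now suppose $Q$ has rank $q\geq2$, and let $\pi:P=\P(Q)\to X$ be the projection.  The composition
\begin{equation}\label{eqn:lift}
T_P\to\pi^*T_X\to\pi^*Q\to\O_P(1)
\end{equation}
is a surjection onto an ample line bundle.  By the case just proved,
\[
n+q-1=2k+1 \quad\text{and}\quad -K_P=\O_P(k+1)
\]
for some $k$.  Restricting the second equation to a fiber $\P^{q-1}$ gives $k+1=q$, and then the first gives $n=q$.  Therefore $\psi$ is an isomorphism, $T_X$ is ample, and $X\isom\P^n$ by \cite{mori}.
\end{proof}

\begin{corollary}
On a smooth projective variety of Picard number one, every hyperplane field is either integrable or a contact structure.
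\end{corollary}

\begin{proof}
We may assume $n\geq2$.  If $L$ is ample, Theorem \ref{thm:ample} applies.  If $-L$ were ample, we would have $H^0(X,\Omega_X\otimes L)=0$ by Akizuki--Nakano vanishing.  In the remaining case $L$ is numerically trivial, so it has a flat unitary connection.  By Hodge theory $\theta$ is closed for this connection, and hence $\theta\wedge d\theta=0$.
\end{proof}

\begin{remark}
The same argument applies to forms with zeroes.  Let $X$ be projective, let $L$ be ample, and let $\theta$ be any section of $\Omega_X\otimes L$, with zero set $Z$.  For all $k\geq0$ we have
\[
\dim D_k(\theta)\leq \dim Z+2k+2,
\]
where $\dim\emptyset=-1$.  To see this, cut $D_k(\theta)$ by $\dim Z+1$ general hyperplanes, so as to avoid $Z$, and use Proposition \ref{prop:rank}(1).  Equality holds for the section of $\Omega_{\P^n}(2)$ given by a skew-symmetric matrix of rank $2k+2$.
\end{remark}

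\section{Curves}\label{sec:curves}

In this section, $\theta:T_X\to L$ is a hyperplane field on a smooth projective variety of dimension $n$.  We study rational curves on which $L$ has negative degree.  As with rational curves on a holomorphic symplectic manifold \cite{ran}, their families have more than the expected dimension.

\begin{lemma}\label{lemma:excess}
Let $u:\P^1\to X$ be a morphism with $\deg u^*L<0$.  Every irreducible component of $\Hom(\P^1,X)$ through $u$ has dimension at least $-K_X\cdot u_*[\P^1]+n+1$.
\end{lemma}

\begin{proof}
Write $\deg u^*L=-d$.  Choose an open neighborhood $M$ of $u$ in the scheme $\Hom(\P^1,X)$, small enough that $\ev^*L\isom\O(-d)$ on $M\times\P^1$.  (Here and below, $\O(i)$ is pulled back from $\P^1$.)  Differentiating $\ev$ in the direction of $\P^1$ gives a map from the pullback of $A_{\O(-d)}\isom\O(1)^{\oplus2}$ to $\ev^*A_L$, preserving $\epsilon$.  Consider the composition
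\[
\O(1)^{\oplus 2}\to \ev^*A_L\xrightarrow{\ \ev^*\omega\ }\ev^*A_L^*\otimes\O(-d).
\]
It sends $\epsilon$ to a nowhere vanishing section, by \eqref{eqn:omega}.  So its restriction to one of the two summands is nonzero on $\{u\}\times\P^1$.  We regard that restriction as a map $\ev^*A_L\to\O(-d-1)$.  Since $\O(-d-1)$ has no nonzero sections on $M\times\P^1$, this map kills $\epsilon$, and so factors through $\ev^*T_X$.  Multiplying by a nonzero form of degree $d-1$ on $\P^1$, we obtain a map
\[
\tau:\ev^*T_X\to\O(-2)
\]
which is nonzero on $\{u\}\times\P^1$.

Now $R^1p_*\tau$ is a map $R^1p_*\ev^*T_X\to\O_M$.  Its fiber at $u$ is the map $H^1(\P^1,u^*T_X)\to H^1(\P^1,\O(-2))$, which is surjective because the restriction of $\tau$ to $\{u\}\times\P^1$ has torsion cokernel.  After shrinking $M$, the lemma follows from (R2).
\end{proof}

The next argument plays Proposition \ref{prop:rank}(2) against the dimension count that underlies the Ionescu--Wi\'sniewski inequality \cite{wisniewski}.

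\begin{proposition}\label{prop:curves}
Let $\pi:X\to V$ be a morphism to a projective variety, such that $-L$ is $\pi$-ample and $-K_X$ is $\pi$-nef.  Then no fiber of $\pi$ contains a rational curve.
\end{proposition}

\begin{proof}
Suppose otherwise.  Among the rational curves contracted by $\pi$, choose one on which $-L$ has the least degree, and let $H$ be a reduced irreducible component of $\Hom(\P^1,X)$ containing its normalization.  The maps in $H$ all have the same numerical class, so they are all contracted by $\pi$.  By Lemma \ref{lemma:excess},
\[
\dim H\geq n+1.
\]
Let $E\subseteq X$ be the closure of the locus swept out by these curves.  The connected group $PGL_2$ preserves $H$, so the evaluation maps $\ev_0,\ev_\infty:H\to E$ are both dominant, and a general $u\in H$ has $u(0)\neq u(\infty)$.

We first observe that $E$ is isotropic.  For general $u\in H$, every tangent vector to $E$ at $u(0)$ is the value of a section $\xi\in H^0(\P^1,u^*T_X)$, by generic smoothness.  But $\theta(\xi)$ is a section of the negative line bundle $u^*L$, so it is zero.

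Next let $I\subseteq E\times E$ be the closure of the image of $(\ev_0,\ev_\infty)$.  The general fiber of $H\to I$ has dimension at most one.  Indeed, otherwise (R1) would break our class into at least two rational curves, each contracted by $\pi$ and of smaller degree.  Hence $\dim I\geq n$.  Take a general point $(x,y)\in I$, so that $y\in E_\reg$, and let $S\subseteq E$ be an irreducible component through $y$ of the fiber of $I$ over $x$.  Then
\[
\dim S\geq\dim I-\dim E\geq\codim E.
\]
On the other hand, $S$ lies in the fiber $\pi^{-1}(\pi(x))$, so $-L$ is ample on $S$.  Proposition \ref{prop:rank}(2) now gives $\dim S<\codim E$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:nef}
If $X$ is weak Fano, then $L$ is nef.
\end{corollary}

\begin{proof}
If not, then by (L3) $L$ is negative on an extremal ray spanned by a rational curve.  The contraction of this ray contradicts Proposition \ref{prop:curves}.
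\end{proof}

\section{Contractions}\label{sec:contractions}

It remains to descend $\theta$ along the morphism defined by $L$.  The nondegeneracy of the resulting form comes from another application of Proposition \ref{prop:rank}.

\begin{proposition}\label{prop:descent}
Let $\theta:T_X\to L$ be a hyperplane field on a smooth projective variety.  Suppose $L=f^*L_W$, where $f:X\to W$ is a surjective morphism with connected fibers, $W$ is normal and projective, and $L_W$ is an ample line bundle.  If the general fiber of $f$ has no nonzero regular one-forms, then $\theta$ descends to a form $\theta_W$ on $W_\reg$, and $(W,L_W,\theta_W)$ is a Fano contact variety.
\end{proposition}

\begin{proof}
Choose a dense open set $W^\circ\subseteq W_\reg$ over which $f$ is smooth and its fibers have no one-forms.  Since $L$ is trivial on the fibers, the image of $\theta$ in $\Omega_{X/W}\otimes L$ vanishes over $W^\circ$.  There $\theta$ is a section of $f^*(\Omega_W\otimes L_W)$, so it comes from a section $\theta_W$ of $\Omega_W\otimes L_W$ on $W^\circ$.  By Lemma \ref{lemma:regular}, $\theta_W$ is regular on all of $W_\reg$.  The identity $\theta=f^*\theta_W$ then holds over $W_\reg$, and it shows that $\theta_W$ has no zeroes.

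Write $w=\dim W$, and let $\omega_W$ be the skew-symmetric map associated to $\theta_W$.  Let $\Gamma$ be either $W$ or a prime divisor in $W$; since $W$ is normal, $\Gamma$ meets $W_\reg$.  Choose a subvariety $Y\subseteq X$ mapping onto $\Gamma$ with finite general fiber, so that $L^{\dim Y}\cdot Y>0$.  For general $y\in Y$, Proposition \ref{prop:rank} gives
\[
\rk\omega_W(f(y))\geq\rk\omega(y)\geq\dim\Gamma+1.
\]
The case $\Gamma=W$ shows that $\omega_W$ is generically nondegenerate, so $w=2k+1$ is odd.  When $\Gamma$ is a divisor, the rank at its general point is even and at least $2k+1$, so it equals $2k+2$.  Thus $\theta_W\wedge(d\theta_W)^k$, which is a section of a line bundle on $W_\reg$, vanishes along no divisor.  It follows that $\theta_W$ is a contact structure, and that $K_W=-(k+1)L_W$ is Cartier.

Finally, we check that $W$ has canonical singularities.  Locally on $W$, trivialize $L_W$, so that $\beta=\theta_W\wedge(d\theta_W)^k$ generates $K_W$.  Its pullback to $X$ is the regular form $\theta\wedge(d\theta)^k$.  Given a resolution $\tilde W\to W$, choose a smooth projective modification of $X$ which maps onto $\tilde W$.  By Lemma \ref{lemma:regular}, $\beta$ is regular on $\tilde W$, as required.
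\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fano}]
We claim that $mL$ is globally generated for all $m\gg0$.  If $-K_X$ is nef and big, this follows from Corollary \ref{cor:nef} and (L1), with $\Delta=0$.  If $L$ is nef and big, let $\Delta$ be the divisor of Corollary \ref{cor:divisor}.  Then $L+\Delta-K_X=(k+2)L$ is nef and big, and $L^{n-1}\cdot\Delta=0$, so the claim follows from (L2) and (L1).

For $m\gg0$, the systems $|mL|$ all define the same morphism $f:X\to W$, with connected fibers and normal image.  Comparing two consecutive values of $m$, we find that $L=f^*L_W$ for a line bundle $L_W$, which is ample.  If $L$ is big, the general fiber $F$ of $f$ is a point.  If $-K_X$ is nef and big, so is $-K_F$; then $H^1(F,\O_F)=0$ by Kawamata--Viehweg vanishing, and hence $H^0(F,\Omega_F)=0$.  In both cases Proposition \ref{prop:descent} applies.
\end{proof}

We give two applications.  By an \emph{adjoint variety} we mean the closed orbit in the projectivized adjoint representation of a simple group.

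\begin{corollary}\label{cor:flag}
Let $G$ be a semisimple group and $P$ a parabolic subgroup.  The hyperplane fields on $G/P$ are exactly the pullbacks of contact structures along projections $G/P\to G/P'$.  The varieties $G/P'$ which occur are those isomorphic to an adjoint variety (possibly of another group).
\end{corollary}

\begin{proof}
The variety $G/P$ is Fano, and the morphism defined by a nef line bundle on it is a projection $G/P\to G/P'$.  Conversely, such projections are smooth, so they pull back hyperplane fields to hyperplane fields.  An ample line bundle on $G/P'$ is very ample, and a contact manifold whose contact line bundle is very ample is an adjoint variety \cite[\S1]{beauville}.
\end{proof}

\begin{corollary}\label{cor:big}
Let $X$ be a smooth projective variety, and let $Q$ be a quotient bundle of $T_X$ such that $\O_{\P(Q)}(1)$ is nef and big.  Then $\O_{\P(Q)}(1)$ is semiample, $\P(Q)$ is a resolution of a Fano contact variety, and $X$ is rationally connected.
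\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:fano} to the hyperplane field \eqref{eqn:lift}, and recall that Fano varieties with canonical singularities are rationally connected \cite{zhang}.
\end{proof}

\begin{remark}
In Theorem \ref{thm:fano}, neither $W$ nor $f$ need be smooth.  The contact threefold $X=\P(T_{\P^1\times\P^1})$ is weak Fano, and $W$ is the projectivized nilpotent cone of $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, which is singular along two conics.  For an example with $W$ smooth, let $X$ be the blowup of $\P^3$ along a line which is not isotropic for the contact form.  The form restricts to a nowhere vanishing form on the line, so its pullback is a hyperplane field on the Fano threefold $X$.  It fails to be a contact structure exactly along the exceptional divisor.
\end{remark}

\begin{remark}
The hypotheses of Theorem \ref{thm:fano} cannot be replaced by rational connectedness of $X$, or by global generation of $L$.  Consider the contact manifold $X=\P(T_Y)$, with $L=\O(1)$.  If $Y$ is the blowup of $\P^2$ at a point, then $X$ is rational and $L$ is not nef.  If $Y$ is an abelian variety, then $L$ is globally generated, but $\theta$ is nonzero on the fibers of the associated morphism.
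\end{remark}

\appendix

\section*{Appendix: Resolutions}

\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

Here we check that every Fano contact variety occurs as the base $W$ in Theorem \ref{thm:fano}, with $L$ nef and big.  Let $f:X\to W$ be the functorial log resolution of a variety with canonical singularities.  We use two facts: regular differential forms on $W_\reg$ extend to regular forms on $X$ \cite[Theorem 1.4]{gkkp}, and vector fields on $W$ lift to $X$ \cite[Corollary 4.7]{gkk}.  Both statements hold over any open subset of $W$.

\begin{proposition}
Let $(W,L_W,\theta_W)$ be a Fano contact variety.  Then $f^*\theta_W$ extends to a hyperplane field $T_X\to f^*L_W$.
\end{proposition}

\begin{proof}
The question is local on $W$, so we may trivialize $L_W$ and regard $\theta_W$ as a one-form $\alpha$ on $W_\reg$.  It extends to a regular form $\tilde\alpha$ on $X$.  Let $v$ be the Reeb field on $W_\reg$, defined by $\alpha(v)=1$ and $d\alpha(v,\cdot)=0$.  Since $W$ is normal, $v$ is a vector field on $W$, and it lifts to a vector field $\tilde v$ on $X$.  The regular function $\tilde\alpha(\tilde v)$ equals $1$ on a dense open set, hence everywhere.  So $\tilde\alpha$ has no zeroes.
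\end{proof}

\end{document}
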